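\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\real}{\mathbb R}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Singularities of extremal solutions in generic domains]{The number of singularities of extremal solutions in generic domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u^\ast$ be the extremal solution of $-\Delta u=\lambda f(u)$ in a bounded domain $\Omega\subset\real^N$ with zero Dirichlet data, where $f$ is positive, nondecreasing, convex and superlinear. We prove, for every such $f$ and every $N$, that in a generic uniformly convex domain the singular set of $u^\ast$ is connected. It is a single point as soon as one of its points is isolated, or the potential $\lambda^\ast f'(u^\ast)$ satisfies an improved Hardy inequality near one of its points. The domains for which it has more than $k$ components form a set of codimension at least $k$. For $f(u)=e^u$ and $N\leq 11$, a generic extremal solution has at most one singular point.
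\end{abstract}

\maketitle

\section{Introduction and main results}

This paper deals with the singularities of the problem
$$
\left\{
\begin{array}{ll}
-\Delta u=\lambda f(u)\ \ \ \ & \mbox{ in } \Omega,\\
u>0 & \mbox{ in } \Omega,\\
u=0 & \mbox{ on } \partial\Omega.
\end{array}
\right. \eqno{(P_\lambda)}
$$
Here $\Omega\subset\real^N$ is a bounded connected open set of class $C^3$, $\lambda>0$, and
\begin{equation}\label{convex}
f\in C^1([0,\infty)) \mbox{ is nondecreasing and convex, }\ f(0)>0,\ \lim_{t\to\infty}\frac{f(t)}{t}=\infty .
\end{equation}
There is a threshold $\lambda^\ast=\lambda^\ast(\Omega)\in(0,\infty)$ below which $(P_\lambda)$ has a minimal classical solution $u_\lambda$, and above which it does not even have a weak supersolution. As $\lambda\uparrow\lambda^\ast$, the functions $u_\lambda$ increase to a stable weak solution $u^\ast$, the extremal solution (see \cite{BCMR,BV}). Its singular set is
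$$\Sigma(\Omega):=\{x\in\overline\Omega:\ u^\ast \mbox{ is unbounded in every neighborhood of } x\}.$$
If $\Omega$ is uniformly convex, moving planes show that $\Sigma(\Omega)\subset\Omega$ (see \cite{DLN}).

Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS} proved that $\Sigma(\Omega)$ is empty when $N\leq9$. When $N\geq10$ it is nonempty for the ball and $f(u)=e^u$ \cite{JL}, and singular extremal solutions have recently been constructed in other convex domains \cite{YZ,Pre}. Brezis and V\'azquez \cite[Open problem 5]{BV} asked whether $f'(u^\ast)$ behaves like $C/r^2$ near the singularities. Villegas \cite{Vi} showed that, already in the ball, $r^2f'(u^\ast)$ can oscillate, although its upper limit is positive and finite. Figalli and Franceschini \cite{FF} obtained an integral version of this last fact in general domains.

In the ball the only possible singularity is the center, and the formulation of the question in \cite{Bre} supposes that the singularity is isolated. In a general domain, the available results bound the size of the singular set. One has $\mathcal H^{N-2}(\Sigma(\Omega)\cap\Omega)=0$ for every $f$, and $\dim_{\mathcal H}(\Sigma(\Omega)\cap\Omega)\leq N-2q_f$, with an explicit exponent $q_f$, under mild conditions on $f$ \cite{FF}. For $e^u$ this is the bound $N-10$ of Wang \cite{Wa}. A local estimate cannot do better, because
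\begin{equation}\label{cyl}
u(x',y)=\log(16/|x'|^2),\qquad (x',y)\in\real^{10}\times\real^{N-10},
\end{equation}
is a stable solution of $-\Delta u=e^u$.

In this paper we show that the picture is much simpler in almost all domains. Fix a smooth bounded domain $\Omega_0$ and an integer $m\geq3$. Let $X=C^m(\overline{\Omega_0};\real^N)$, let $\mathcal O\subset X$ be the open set of embeddings, and write $\Omega_F=F(\Omega_0)$. If $\Omega_0$ is a ball, the $F$ for which $\Omega_F$ is uniformly convex form an open set. A property holds for a \emph{generic} uniformly convex domain if it holds outside a meager subset of this open set.

We say that $x\in\Omega$ is \emph{tame} if there are a ball $B\subset\Omega$ centered at $x$, $q>2$ and $C>0$ such that
\begin{equation}\label{tame}
\|\xi\|_{L^q}^2\leq C\int_B\left(|\nabla\xi|^2-\lambda^\ast f'(u^\ast)\xi^2\right)dx\quad\mbox{for every }\xi\in C_c^\infty(B).
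\end{equation}
Regular points are tame. By the improved Hardy inequality of \cite{BV}, so is a point near which $\lambda^\ast f'(u^\ast)\leq (N-2)^2/(4r^2)$, and this covers all the examples of \cite{Vi}. Inequality \eqref{tame} also holds for \eqref{cyl}, by an inequality of Maz'ya \cite{Ma}, and whenever $(1+\delta)\lambda^\ast f'(u^\ast)$ satisfies the stability inequality in $B$ for some $\delta>0$.

\begin{theorem}\label{generic}
Assume that $N\geq10$ and that $f$ satisfies \eqref{convex}. Then, for a generic uniformly convex domain $\Omega$, the set $\Sigma(\Omega)$ is empty or connected. If it contains an isolated point or a tame point, then it consists of that point alone.
\end{theorem}

Note that nothing is assumed on the growth or the oscillation of $f$, and that the dimension is arbitrary. Generic boundedness is not to be expected: for $e^u$ and $N\geq11$, D\'avila and Dupaigne \cite{DD} proved that the singularity survives small deformations of the ball.

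The next result measures how exceptional the other configurations are, in domains of any shape. Suppose that $\Sigma(\Omega)\subset\Omega$, let $W\subset\Sigma(\Omega)$ be the compact set of points that are not tame, and put
$$\mathfrak n(\Omega):=\#(\Sigma(\Omega)\setminus W)+\#\{\mbox{connected components of }W\}.$$
This number is at least the number of components of $\Sigma(\Omega)$. A \emph{Lipschitz surface of codimension $k$} is the graph of a Lipschitz map $X_1\to X_2$, where $X=X_1\oplus X_2$, $X_1$ is closed and $\dim X_2=k$.

\begin{theorem}\label{codim}
Assume that $N\geq10$, that $f$ satisfies \eqref{convex}, and let $k\geq1$. Then the set of $F\in\mathcal O$ such that $\Sigma(\Omega_F)\subset\Omega_F$ and $\mathfrak n(\Omega_F)>k$ is contained in a countable union of Lipschitz surfaces of codimension $k$.
\end{theorem}

In particular, the exceptional set of Theorem \ref{generic} is also Haar null. Singular sets with infinitely many components, or with a tame point that is not isolated, have infinite codimension.

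For the model nonlinearities we can count the singular points with no condition on $u^\ast$.

\begin{theorem}\label{models}
Assume that either
\begin{enumerate}
\item[i)] $f(u)=e^u$ and $N\leq11$, or
\item[ii)] $f(u)=(1+u)^p$, $p>1$, and $N<3+\frac{4p}{p-1}+4\sqrt{\frac{p}{p-1}}$.
\end{enumerate}
Then, for every $k\geq1$, the set of $F\in\mathcal O$ such that $\Sigma(\Omega_F)\subset\Omega_F$ has more than $k$ points is contained in a countable union of Lipschitz surfaces of codimension $k$. In particular, in a generic uniformly convex domain $u^\ast$ has at most one singular point.
\end{theorem}

Note that i) includes $N=11$, where the solution \eqref{cyl} is singular along a line. We do not obtain a single point for all $f$ and $N$: outside the range of Theorem \ref{models}, our results leave open that a generic singular set is a continuum with no tame point. We do not treat singularities on the boundary of a nonconvex domain.

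The proofs use no asymptotics of $f'(u^\ast)$. Each singular point gives rise to a positive solution of the linearized equation. By convexity, this solution yields a linear inequality satisfied by all other extremal solutions. When two nearby domains have singularities, their inequalities point in opposite directions and become equations on the deformation between them. Unique continuation shows that these equations are independent.

Positive weak solutions of the linearized equation at $u^\ast$ were found by Cabr\'e and Martel \cite{CM}. We construct ours as Martin kernels, by normalizing Green functions. The covering argument is modeled on that of Zaj\'{\i}\v{c}ek \cite{Za} for the points where a monotone operator is multivalued. Related genericity theorems are known, in low dimensions and by other methods, for minimal hypersurfaces \cite{Sm,CMS}, the obstacle problem \cite{FRS} and parabolic blow-up \cite{HV}.

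\section{Proof of the main results}

Suppose that $\Sigma=\Sigma(\Omega)$ is a nonempty subset of $\Omega$. Replacing $\Omega$ by $\sqrt{\lambda^\ast}\,\Omega$, we may assume that $\lambda^\ast=1$; such a domain is called \emph{normalized}. We write $u=u^\ast$, $V=f'(u)$ and $L=-\Delta-V$.

By \cite{CFRS}, $u\in W_0^{1,2}(\Omega)$. By \cite[Theorem 2.4]{FF}, a stable $W^{1,2}_\loc$ solution for a nonnegative, nondecreasing and convex nonlinearity is continuous with values in $(-\infty,+\infty]$. Hence $\Sigma=\{u=+\infty\}$ is a compact polar set. In particular $\mathcal H^{N-1}(\Sigma)=0$ and $\Omega\setminus\Sigma$ is connected. Moreover $u\in C^2(\overline\Omega\setminus\Sigma)$ and $\partial_\nu u<0$ on $\partial\Omega$, where $\nu$ is the outer normal.

Take $\lambda_j\uparrow1$ and put $u_j=u_{\lambda_j}$, $V_j=\lambda_jf'(u_j)$, $L_j=-\Delta-V_j$. Then $u_j\uparrow u$ at every point, $V_j\uparrow V$ in $\Omega\setminus\Sigma$, and
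$$Q_j(\xi):=\int\left(|\nabla\xi|^2-V_j\xi^2\right)\geq\int\left(|\nabla\xi|^2-V\xi^2\right)\geq0\quad\mbox{for }\xi\in C_c^\infty(\Omega).$$

Since $\Omega\setminus\Sigma$ is connected, there is a finite union $Z\subset\Omega$ of closed dyadic cubes such that $\Sigma$ lies in the interior of $Z$ and $\Omega\setminus Z$ is connected. We also choose
\begin{equation}\label{choice}
\begin{gathered}
\chi\in C_c^\infty(\Omega),\quad 0\leq\chi\leq1,\quad \chi=1\mbox{ near }Z,\\
\kappa\in C_c^\infty(\Omega\setminus\supp\chi),\quad\kappa\geq0,\quad\kappa\not\equiv0 .
\end{gathered}
\end{equation}
Let $G_j$ be the inverse of $L_j+\kappa$ with zero Dirichlet data. It preserves positivity and increases with $j$. The term $\kappa$ is needed because $L$ may fail to have a Green function. For $g\in H:=L^2(\kappa\,dx)$ and $x\in\Sigma$, define
$$h_j=G_j\kappa,\qquad \Phi_{g,j}=G_j(\kappa g),\qquad \Phi_{x,j}=\frac{G_j\delta_x}{h_j(x)} .$$

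\begin{lemma}\label{bounds}
The sequences $h_j$, $G_j1$, $\Phi_{g,j}$ and $\Phi_{x,j}$ are bounded in $L^1(\Omega)$, in $W^{2,2}_\loc(\overline\Omega\setminus\Sigma)$ and in $C^{1,1/2}_\loc(\overline\Omega\setminus(\Sigma\cup\supp\kappa))$. The bounds for $\Phi_{g,j}$ are proportional to $\|g\|_H$. Moreover $\Phi_{g,j}\to\Phi_g$ and, along a subsequence, $\Phi_{x,j}\to\Phi_x>0$, where the limits vanish on $\partial\Omega$ and
\begin{equation}\label{limits}
L\Phi_g=\kappa(g-\Phi_g),\qquad L\Phi_x=-\kappa\Phi_x\qquad\mbox{in }\Omega\setminus\Sigma .
\end{equation}
The operator $Tg=\Phi_g$ is compact and self-adjoint on $H$, $\|T\|\leq1$, and $Tg>0$ whenever $g\geq0$, $g\neq0$.
\end{lemma}

\begin{proof}
Let $-\Delta\zeta=\kappa$ and $-\Delta e=1$ with zero boundary values. By Hopf's lemma, $e\leq C\zeta$. If $\Phi=G_j\theta$ for a finite measure $\theta\geq0$, then $-\Delta\Phi=\mu-\kappa\Phi$ with $\mu=\theta+V_j\Phi\geq0$. Therefore
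$$\int\Phi\leq\int e\,d\mu\leq C\int\zeta\,d\mu=C\int\kappa\Phi\,(1+\zeta)\leq C\int\kappa\Phi .$$
Testing the equation of $\Phi_{g,j}$ with $\Phi_{g,j}$ and using $Q_j\geq0$, we get $\|\Phi_{g,j}\|_H\leq\|g\|_H$. This gives the $L^1$ bound for $\Phi_{g,j}$ (treat $g^+$ and $g^-$ separately), and hence for $h_j$. By symmetry of $G_j$, $\int\kappa\,G_j1=\int h_j$ and $\int\kappa\Phi_{x,j}=1$, which gives the other two $L^1$ bounds.

The remaining bounds follow from elliptic estimates, because $V_j$ is locally uniformly bounded in $\overline\Omega\setminus\Sigma$. The sequence $\Phi_{g,j}$ is monotone if $g\geq0$, so it converges for every $g$. Compactness of $T$ follows from the $W^{2,2}$ bound, and symmetry from that of $G_j$. The positivity statements follow from the strong maximum principle in $\Omega\setminus\Sigma$.
\end{proof}

From now on we consider finitely many singular points at a time, and use a common subsequence for them. Put $K=\supp\nabla\chi$ and
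$$R[\Phi]:=-2\nabla\chi\cdot\nabla\Phi-\Phi\,\Delta\chi\in C(K).$$

\begin{proposition}\label{key}
Let $v$ be the extremal solution of any normalized domain $\Omega'\supset\supp\chi$. Then
\begin{enumerate}
\item[i)] $\int R[\Phi]\,(v-u)\geq0$, both for $\Phi=\Phi_x$ with $x\in\Sigma$ and for $\Phi=\Phi_g$ with $g\geq0$.
\item[ii)] $\int\chi\,(u-v)^+\leq C\int_K(u-v)^+$, where $C$ does not depend on $\Omega'$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $v_\mu$ is the minimal solution of $(P_\mu)$ in $\Omega'$, the function $v_\mu(\cdot/\sqrt\mu)$ is a classical solution of $-\Delta v=f(v)$ near $\supp\chi$ for $\mu<1$ close to $1$. It tends to $v$ in $L^1(\supp\chi)$ as $\mu\uparrow1$. We may thus assume that $v$ is such a classical solution. By convexity,
\begin{equation}\label{super}
L_j(v-u_j)\geq(1-\lambda_j)f(v)\geq0 .
\end{equation}
Multiply by $\chi\Phi_{x,j}$ and integrate. Since $\kappa\chi=0$, we obtain
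$$\int R[\Phi_{x,j}]\,(v-u_j)+\frac{v(x)-u_j(x)}{h_j(x)}\geq0 .$$
The last term is negative for large $j$, because $u_j(x)\to+\infty$. Letting $j\to\infty$ gives i) for $\Phi_x$. For $\Phi_g$ the computation is the same, without the last term.

By \eqref{super} and Kato's inequality, $L_j(u_j-v)^+\leq0$. Testing with $\chi\,G_j1$ gives $\int(u_j-v)^+(\chi+R[G_j1])\leq0$. Since $R[G_j1]$ is uniformly bounded, ii) follows.
\end{proof}

We say that $x_0,\dots,x_k\in\Sigma$ are \emph{independent} if, for every choice of $Z$, $\chi$, $\kappa$ and of the subsequence, a relation
\begin{equation}\label{relation}
\sum_{i=0}^kc_i\Phi_{x_i}+\Phi_g=0\quad\mbox{in }\Omega\setminus\Sigma,\qquad c_i\in\real,\ g\in H,
\end{equation}
forces $c_0=\dots=c_k=0$. Given such points, we call $\psi\in C^1(\overline\Omega\setminus Z)$ \emph{admissible} if $L\psi=0$ in $\Omega\setminus Z$ and $\int R[\Phi]\psi=0$ for $\Phi=\Phi_{x_0},\dots,\Phi_{x_k}$ and for all $\Phi=\Phi_g$, $g\in H$.

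\begin{proposition}\label{linear}
Let $x_0,\dots,x_k$ be independent. Then
\begin{enumerate}
\item[i)] An admissible function that vanishes on $\partial\Omega$ is identically zero.
\item[ii)] There is a space $\mathcal N\subset C(\partial\Omega)$ of dimension $k+1$ such that $\int_{\partial\Omega}\sigma\psi=0$ for every $\sigma\in\mathcal N$ and every admissible $\psi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\psi$ be admissible and let $\Phi$ be a linear combination of the $\Phi_{x_i}$ and some $\Phi_g$. By \eqref{limits}, $L((1-\chi)\Phi)=L\Phi-R[\Phi]$ in $\Omega\setminus\Sigma$. Green's formula then yields
\begin{equation}\label{green}
\int_{\Omega\setminus Z}\psi\,L\Phi+\int_{\partial\Omega}\psi\,\partial_\nu\Phi=\int R[\Phi]\psi=0 .
\end{equation}

i) If $\psi=0$ on $\partial\Omega$, then \eqref{green} gives $\int\kappa\psi(g-Tg)=0$ for every $g$, that is, $T\psi=\psi$. If $\psi$ changed sign in $\{\kappa>0\}$, we would have $T|\psi|>|T\psi|=|\psi|$ there, contrary to $\|T\|\leq1$. Taking $\Phi=\Phi_{x_0}$ in \eqref{green}, we get $\int\kappa\psi\Phi_{x_0}=0$. Hence $\psi=0$ in $\{\kappa>0\}$, and unique continuation gives $\psi=0$ in the connected set $\Omega\setminus Z$.

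ii) The map $(c,g)\mapsto g-Tg-\sum c_i\Phi_{x_i}$, from $\real^{k+1}\times H$ to $H$, is Fredholm of index $k+1$. So its kernel has dimension at least $k+1$. For $(c,g)$ in the kernel, $\Psi=\sum c_i\Phi_{x_i}+\Phi_g$ equals $g$ in $\{\kappa>0\}$. Thus $L\Psi=0$ in $\Omega\setminus\Sigma$, and $\int_{\partial\Omega}\psi\,\partial_\nu\Psi=0$ by \eqref{green}.

It remains to see that $(c,g)\mapsto\partial_\nu\Psi$ is injective on the kernel. If $\partial_\nu\Psi=0$, then $\Psi$ has zero Cauchy data on $\partial\Omega$, and so $\Psi=0$ in $\Omega\setminus\Sigma$ by unique continuation. Hence $g=0$, and $c=0$ by independence.
\end{proof}

\begin{proposition}\label{cover}
Let $k\geq1$, and let $\mathcal E$ be the set of $F\in\mathcal O$ such that $\Sigma(\Omega_F)\subset\Omega_F$ and the normalized domain has $k+1$ independent singular points. Then $\mathcal E$ is contained in a countable union of Lipschitz surfaces of codimension $k$.
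\end{proposition}

\begin{proof}
For $F\in\mathcal E$ let $t_F=\sqrt{\lambda^\ast(\Omega_F)}$, and let $u_F$ be the extremal solution of the normalized domain $D_F=t_F\Omega_F$. We can choose $Z$, $\chi$ and $\kappa$ for $D_F$ from fixed countable families. We then fix independent points $x_i$, functions $\Phi_{x_i}$, and an integer $M$ that bounds both $u_F$ in $D_F\setminus Z$ and the constant in Proposition \ref{key} ii). It suffices to cover a subset $\mathcal E_0\subset\mathcal E$ on which $Z$, $\chi$, $\kappa$ and $M$ are the same.

Let $\{g_l\}$ be dense among the nonnegative elements of $H$. To each $F\in\mathcal E_0$ we attach the data
\begin{equation}\label{data}
F\in X,\quad t_F\in\real,\quad u_F\in L^1(\real^N),\quad R[\Phi_{x_i}]\in C(K),\quad R[\Phi_{g_l}]\in C(K),
\end{equation}
where $u_F$ is extended by zero. They lie in a countable product of separable spaces, and so they induce a separable metrizable topology $\tau$ on $\mathcal E_0$.

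We claim that for each $F\in\mathcal E_0$ there is a bounded linear surjection $\Lambda:X\to\real^k$ such that
\begin{equation}\label{cone}
\Lambda(F''-F')=o(\|F''-F'\|_X)\quad\mbox{as }F',F''\to F\mbox{ in }\tau .
\end{equation}
Assume this, and write $X=\ker\Lambda\oplus X_2$. In a small $\tau$-neighborhood of $F$, the $X_2$ component of $F''-F'$ has norm at most $\frac12\|F''-F'\|_X$. That neighborhood is therefore a Lipschitz graph over a subset of $\ker\Lambda$, and the graph extends to all of $\ker\Lambda$. Countably many such neighborhoods cover $\mathcal E_0$, and the proposition follows.

To prove the claim, write $\Omega=D_F$, $u=u_F$ and $P=t_FF$. For $\sigma$ in the space $\mathcal N$ of Proposition \ref{linear}, define
$$\Lambda_\sigma(\gamma)=\int_{\partial\Omega}\sigma\,\partial_\nu u\;(\gamma\circ P^{-1})\cdot\nu,\qquad\gamma\in X .$$
Since $\partial_\nu u<0$, these functionals form a space of dimension $k+1$. Let the components of $\Lambda$ be $k$ linearly independent ones that vanish at $F$.

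Take sequences $F'\neq F''$ converging to $F$ in $\tau$; we omit the index of the sequences. Put $\varepsilon=\|F''-F'\|_X$, and denote by $t',u'$ and $t'',u''$ the corresponding objects. It is enough to prove \eqref{cone} along a subsequence.

Let $\vartheta$ be a smooth function equal to $1$ near $\partial\Omega$ and to $0$ near $\supp\chi$. Set
$$Y'=\vartheta\,(t'F'\circ P^{-1}-\id),\qquad w'=u'\circ(\id+Y'),$$
and define $Y''$, $w''$ in the same way. Then $Y'\to0$ in $C^m(\overline\Omega)$, and eventually $\id+Y'$ is a diffeomorphism of $\overline\Omega$ onto $\overline{D_{F'}}$ which is the identity near $\supp\chi$. We have $-\mathcal A(Y')w'=f(w')$, where $\mathcal A(Y)$ is the pullback of the Laplacian, whose coefficients depend smoothly on $\nabla Y$ and $D^2Y$. Since $w',w''\leq M$ in $\Omega\setminus Z$ and they vanish on $\partial\Omega$, Schauder estimates and the convergence in $L^1$ show that $w',w''\to u$ in $C^2_\loc(\overline\Omega\setminus Z)$.

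\medskip
\noindent\emph{Step 1: $|t''-t'|\leq C\varepsilon$.} Let $\bar Y=\vartheta\,(t'F''\circ P^{-1}-\id)$, so that $\|\bar Y-Y'\|_{C^2}\leq C\varepsilon$. The function $\bar w=w'\circ(\id+\bar Y)^{-1}$ is defined in $t'\Omega_{F''}$, vanishes on its boundary, and satisfies
$$-\Delta\bar w\geq f(\bar w)-C\varepsilon\geq(1-C'\varepsilon)f(\bar w)$$
in the weak sense. Hence $(t''/t')^2=\lambda^\ast(t'\Omega_{F''})\geq1-C'\varepsilon$. Exchanging $F'$ and $F''$ completes the step. It follows that $\|Y''-Y'\|_{C^m}\leq C\varepsilon$.

\medskip
\noindent\emph{Step 2: the linearized problem.} Let $S$ be the closure of $\Omega\cap\{\chi<1\}$. It is a compact subset of $\overline\Omega\setminus Z$ containing $K$. Put
$$z=w''-w',\qquad d=\varepsilon+\|z\|_{L^1(S)} .$$
On $\supp\chi$ we have $z=u''-u'$. Applying Proposition \ref{key} ii) to $(u',u'')$ and to $(u'',u')$, we get $\|z\|_{L^1(\Omega)}\leq Cd$. In $\Omega\setminus Z$,
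$$-\mathcal A(Y')z-\Big(\int_0^1f'(w'+sz)\,ds\Big)z=\big(\mathcal A(Y'')-\mathcal A(Y')\big)w''=O(\varepsilon),$$
and the coefficient of $z$ tends to $V$ locally uniformly in $\overline\Omega\setminus Z$. By $W^{2,p}$ estimates, along a subsequence, $z/d\to\tilde\psi$ in $C^1_\loc(\overline\Omega\setminus Z)$, with $\tilde\psi=0$ on $\partial\Omega$. We may also assume that $(Y''-Y')/d\to Y$ in $C^2(\overline\Omega)$. From
$$z(x)=(u''-u')(x+Y''(x))+u'(x+Y''(x))-u'(x+Y'(x))$$
we see that $(u''-u')/d\to\psi:=\tilde\psi-Y\cdot\nabla u$ locally uniformly in $\Omega\setminus Z$. Consequently
\begin{equation}\label{hadamard}
L\psi=0\ \mbox{ in }\Omega\setminus Z,\qquad\psi=-(Y\cdot\nu)\,\partial_\nu u\ \mbox{ on }\partial\Omega .
\end{equation}

Let $R$ be any of the functions $R[\Phi_{x_i}]$, $R[\Phi_{g_l}]$ attached to $F$ in \eqref{data}, and let $R'$, $R''$ be the corresponding ones for $F'$, $F''$. Proposition \ref{key} i), used in both directions, gives $\int R'z\geq0\geq\int R''z$. Since $R'$ and $R''$ tend to $R$ uniformly,
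$$0\leq\int R'z\leq\int(R'-R'')z=o(d).$$
Thus $\int R\psi=0$. The map $g\mapsto R[\Phi_g]$ is linear and continuous, so $\psi$ is admissible.

\medskip
\noindent\emph{Step 3: conclusion.} If $\varepsilon/d\to0$ along a subsequence, then $Y=0$ by Step 1. In that case $\psi$ vanishes on $\partial\Omega$ and $\|\psi\|_{L^1(S)}=1$, which contradicts Proposition \ref{linear} i). Therefore $d\leq C\varepsilon$.

On $\partial\Omega$ we have $Y''-Y'=(t''F''-t'F')\circ P^{-1}$. By \eqref{hadamard} and Proposition \ref{linear} ii), $\Lambda(t''F''-t'F')=o(d)=o(\varepsilon)$. Finally,
$$t''\Lambda(F''-F')=\Lambda(t''F''-t'F')-(t''-t')\Lambda F'=o(\varepsilon),$$
by Step 1 and because $\Lambda F'\to\Lambda F=0$. This proves \eqref{cone}.
\end{proof}

It remains to decide when singular points are independent. We return to a fixed normalized domain. Suppose that \eqref{relation} holds, and put
$$\Psi_j=\sum_ic_i\Phi_{x_i,j}+\Phi_{g,j}.$$
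Then $\Psi_j$ is bounded in $L^1(\Omega)$ and tends to zero in $C^1_\loc(\Omega\setminus(\Sigma\cup\supp\kappa))$. In the interior of $\{\chi=1\}$,
\begin{equation}\label{poles}
L_jh_j=0,\qquad L_j\Psi_j=\sum_i\frac{c_i}{h_j(x_i)}\,\delta_{x_i}.
\end{equation}
Hence $c_l$ is the flux of the vector field $\Psi_j\nabla h_j-h_j\nabla\Psi_j$ out of any region that contains $x_l$ and no other $x_i$. The difficulty is that the boundary of such a region may have to cross $\Sigma$.

\begin{lemma}\label{indep}
Let $x_0,\dots,x_k\in\Sigma$ be distinct points, no two of which lie in the same component of $W$. Then they are independent.
\end{lemma}

\begin{proof}
Fix $l$. There is a smooth function $\eta$, supported in the interior of $\{\chi=1\}$, such that $\eta=1$ near $x_l$, $\eta=0$ near the other $x_i$, and $\supp\nabla\eta\cap W=\emptyset$. If $x_l$ is tame, take $\eta$ supported in a small ball. If $x_l\in W$, the compact set $W$ has a relatively open and closed subset containing $x_l$ and no other $x_i$, and we take $\eta=1$ near that subset and supported close to it.

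Let $\zeta$ be a cutoff equal to $1$ near $\supp\nabla\eta$, whose support $A$ lies in the interior of $\{\chi=1\}$ and avoids $W$ and all the $x_i$. By \eqref{poles},
$$c_l=\int h_j^2\,\nabla(\Psi_j/h_j)\cdot\nabla\eta,\qquad
\int h_j^2\,|\nabla(\zeta\Psi_j/h_j)|^2=Q_j(\zeta\Psi_j)=\int\Psi_j^2|\nabla\zeta|^2 .$$
Therefore
\begin{equation}\label{cl}
|c_l|\leq C\,\|h_j\|_{L^2(A)}\|\Psi_j\|_{L^2(A)} .
\end{equation}

Each point of $A$ is the center of a ball $B$ in which \eqref{tame} holds and $\varphi=h_j$, $\varphi=\Psi_j$ both solve $L_j\varphi=0$. Let $\omega\in C_c^\infty(B)$ be a cutoff. Define $\theta\in(0,1)$ by $\frac12=\frac\theta q+1-\theta$, and let $a=1/(1-\theta)$. By \eqref{tame} and H\"older's inequality,
$$\|\omega^a\varphi\|_q\leq C\,Q_j(\omega^a\varphi)^{1/2}\leq C\|\omega^{a-1}\varphi\|_2\leq C\|\omega^a\varphi\|_q^{\theta}\,\|\varphi\|_{L^1(B)}^{1-\theta}.$$
Thus $h_j$ and $\Psi_j$ are bounded in $L^q(A)$ for some $q>2$. As $\Psi_j\to0$ almost everywhere in $A$, we get $\Psi_j\to0$ in $L^2(A)$, and \eqref{cl} gives $c_l=0$.
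\end{proof}

\noindent\textbf{Proof of Theorems \ref{generic} and \ref{codim}.}
If $\mathfrak n(\Omega_F)>k$, then there are $k+1$ singular points as in Lemma \ref{indep}. So Theorem \ref{codim} follows from Proposition \ref{cover}.

A Lipschitz surface of codimension one is closed and has empty interior. Hence $\mathfrak n(\Omega)\leq1$ for a generic uniformly convex domain. This means that $\Sigma(\Omega)$ is empty, or is a single tame point, or coincides with $W$ and is connected. A connected set with an isolated point is reduced to that point, and Theorem \ref{generic} follows. \qed

\medskip

For the exponential we replace tameness by an estimate on well chosen spheres. In the next proof, the case $s=0$ of Step 1 is the estimate of Crandall and Rabinowitz \cite{CR}, and Step 2 is a form of the $\varepsilon$-regularity theorem of \cite{Wa}.

\begin{lemma}\label{exp}
Let $f(u)=e^u$ and $N\in\{10,11\}$. Then any distinct points $x_0,\dots,x_k\in\Sigma$ are independent.
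\end{lemma}

\begin{proof}
Fix $l$, take $x_l$ as the origin, and choose $r_0$ such that $\overline{B_{4r_0}}$ lies in the interior of $\{\chi=1\}$ and contains no other $x_i$. Let $U=u_j+\log\lambda_j$, so that $-\Delta U=e^U=V_j$. We may assume that $U\geq-1$. Let $\mathcal P_j$ consist of $h_j$, the $\Phi_{x_i,j}$, and those of $\Phi_{g^\pm,j}$ that are not zero. These are positive solutions of $-\Delta\varphi=e^U\varphi$ in $B_{4r_0}\setminus\{0\}$, bounded in $L^1$. All constants below are independent of $j$.

\medskip
\noindent\emph{Step 1.} Let $0\leq s<1$ and $\beta>0$ satisfy $(\beta+s)^2<4\beta$. Let $\varphi>0$ solve $-\Delta\varphi=e^U\varphi$ near the support of a cutoff $\omega$. We show that
\begin{equation}\label{weighted}
\int\varphi^s\,(\omega^2e^U)^{\beta+1}\leq C\,\|\nabla\omega\|_\infty^{2\beta+2}\int_{\supp\omega}\varphi^s .
\end{equation}
Put $\gamma=\log\varphi$ and $E=\varphi^se^{\beta U}$. Since $-\Delta\gamma=e^U+|\nabla\gamma|^2$, for every constant $a$ we have
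\begin{multline*}
\operatorname{div}\big(E(a\nabla U-\nabla\gamma)\big)\\
=E\left[a\beta|\nabla U|^2+(as-\beta)\nabla U\cdot\nabla\gamma+(1-s)|\nabla\gamma|^2+(1-a)e^U\right].
\end{multline*}
For $a=1$ the quadratic form in $(\nabla U,\nabla\gamma)$ is positive definite, because $(\beta-s)^2<4\beta(1-s)$. So for some $a<1$ the bracket is at least $c\,(|\nabla U|^2+|\nabla\gamma|^2+e^U)$. Multiplying by $\omega^{2\beta+2}$ and integrating, we find
$$\int\varphi^s(\omega^2e^U)^{\beta+1}\leq C\int\varphi^s(\omega^2e^U)^{\beta}\,|\nabla\omega|^2 ,$$
and H\"older's inequality gives \eqref{weighted}. Taking $s=0$ and $\varphi=h_j$, we obtain, for $B_{2r}(y)\subset B_{4r_0}$ and $0<\beta<4$,
\begin{equation}\label{morrey}
\int_{B_r(y)}e^{(\beta+1)U}\leq C\,r^{N-2\beta-2}.
\end{equation}

\medskip
\noindent\emph{Step 2.} Let $\rho(x)=c_\ast e^{-U(x)/2}$. We show that, if $c_\ast>0$ is small enough, then for $r_0\leq|x|\leq2r_0$ and $\varphi\in\mathcal P_j$,
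\begin{equation}\label{harnack}
e^U\simeq\rho(x)^{-2}\ \mbox{ and }\ \varphi\simeq\varphi(x)\ \mbox{ in }B_{\rho(x)}(x),\qquad|\nabla\varphi(x)|\leq C\,\frac{\varphi(x)}{\rho(x)} ,
\end{equation}
where $\simeq$ means that the quotient lies between two positive constants.

Write $(\cdot)_{y,r}$ for the mean over $B_r(y)$, with $y\in B_{3r_0}$ and $r\leq r_0/4$. By \eqref{morrey}, $(e^U)_{y,r}\leq Cr^{-2}$. Writing $U$ as a Newtonian potential plus a harmonic function, we deduce that $(|\nabla U|)_{y,r}\leq C/r$. Put $M(y,r)=(U)_{y,r}+2\log r$. By the John--Nirenberg inequality, $((r^2e^U)^\delta)_{y,r}\leq Ce^{\delta M(y,r)}$ for some $\delta\in(0,1)$. Interpolating with the case $\beta=1$ of \eqref{morrey}, we get $r^2(e^U)_{y,r}\leq Ce^{\theta M(y,r)}$ for some $\theta>0$. The mean value formula now gives
$$(U)_{y,r/2}\leq(U)_{y,r}+Ce^{\theta M(y,r)} .$$
If $M(y,r)\leq-C_0$, with $C_0$ large, then $M(y,2^{-i}r)\leq M(y,r)-i$ by induction on $i$. Summing the above inequality over these radii, we find $U(y)+2\log r\leq M(y,r)+1$.

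Let $\rho=\rho(x)$. As $U$ is superharmonic, $M(x,\rho)\leq2\log c_\ast$. By the bound on $(|\nabla U|)_{y,r}$, it follows that $M(y,\rho)\leq2\log c_\ast+C$ for $y\in B_{2\rho}(x)$. Hence $e^U\leq\rho^{-2}$ in $B_{2\rho}(x)$ if $c_\ast$ is small. Interior estimates then give $|\nabla U|\leq C/\rho$ in $B_\rho(x)$. This and Harnack's inequality prove \eqref{harnack}.

\medskip
\noindent\emph{Step 3.} The pair $s=1/4$, $\beta=3.45$ is allowed in Step 1, since $3.7^2<13.8$. So the measures
$$\mu_j=\sum_{\varphi\in\mathcal P_j}\varphi^{1/4}e^{4.45\,U}dx\quad\mbox{on }B_{3r_0}\setminus B_{r_0/2}$$
have bounded mass. By \eqref{morrey}, $\int_{B_{2r_0}}e^{4.95\,U}$ is bounded as well. Apply the Hardy--Littlewood maximal inequality to the image of $\mu_j$ under $x\mapsto|x|$, and Fubini's theorem to the last integral. We find $r_j\in(r_0,2r_0)$ such that
$$\mu_j\big(\{r_j-\rho<|x|<r_j+\rho\}\big)\leq C\rho\ \mbox{ for all }\rho>0,\qquad\int_{\partial B_{r_j}}e^{4.95\,U}\leq C .$$
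Let $|x|=r_j$, $\rho=\rho(x)$ and $\varphi\in\mathcal P_j$. By \eqref{harnack},
$$\varphi(x)^{1/4}\rho^{N-8.9}\leq C\mu_j(B_\rho(x))\leq C\rho .$$
Since $N\leq11$, this gives $\varphi(x)\leq C\rho^{-4.4}$. Using \eqref{harnack} again,
$$J_j:=|\Psi_j\nabla h_j-h_j\nabla\Psi_j|\leq C\rho^{-9.8}\leq Ce^{4.9\,U}\quad\mbox{on }\partial B_{r_j}.$$
Hence the functions $y\mapsto J_j(r_jy)$ are uniformly integrable on the unit sphere. Along a subsequence $r_j$ converges, and these functions tend to zero almost everywhere, because $\mathcal H^{N-1}(\Sigma)=0$. By \eqref{poles}, $|c_l|\leq\int_{\partial B_{r_j}}J_j\to0$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{models}.}
We may assume that $N\geq10$, since otherwise there are no singular points. Case i) follows from Lemma \ref{exp} and Proposition \ref{cover}. In case ii), \cite[Theorem 2.18]{FF} gives
$$\dim_{\mathcal H}\Sigma(\Omega_F)\leq N-2-\frac{4p}{p-1}-4\sqrt{\frac{p}{p-1}}<1 .$$
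Thus $\Sigma(\Omega_F)$ is totally disconnected, $\mathfrak n(\Omega_F)$ is its number of points, and Theorem \ref{codim} applies. The last assertion of the theorem is the case $k=1$. \qed

\end{document}
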